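\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,tcolorbox}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}

\newcommand{\lcs}{\textsf{LCS}}
\newcommand{\flcs}{\mathsf{lcs}(s,\bar s)}
\newcommand{\fr}{\mathsf{fr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Project}{\textsf{Project}}
\newcommand{\Estimate}{\textsf{Estimate}}
\newcommand{\Report}{\textsf{Report}}

\title{Approximating \lcs\ in Linear and Near-Linear Time:\\ Down to a Polylogarithmic Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Computing the longest common subsequence (\lcs) of two strings of length $n$ requires essentially quadratic time under the Strong Exponential Time Hypothesis, and fast approximation has proved difficult too. In linear time, the approximation factor has been lowered from $\sqrt n$ to $n^{0.498}$, then to $n^{0.4}$, and then to $\exp(\log n/(\log\log n)^{c})$ for a constant $c>0$. To our knowledge, nothing substantially better was known in any truly subquadratic time.

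In this work, we give a randomized algorithm that, for any fixed $\varepsilon>0$, runs in time $O(n^{1+\varepsilon})$ and approximates \lcs\ within a factor of $(\log n)^{O(1/\varepsilon^2)}$. In time $O(n)$, we obtain a factor of $2^{O((\log n)^{2/3}(\log\log n)^{1/3})}$. Both algorithms work for large alphabets, make no assumption on the solution size, and report an actual common subsequence.
\end{abstract}

\section{Introduction}
Given two strings $s$ and $\bar s$ of length $n$, the longest common subsequence problem (\lcs) asks for a longest string that can be obtained from each of them by deleting characters. The textbook dynamic program solves the problem in time $O(n^2)$~\cite{WF}, and the Strong Exponential Time Hypothesis rules out a truly subquadratic exact algorithm~\cite{ABW,BK}. It is thus natural to ask how good a solution can be found in linear or near-linear time.

For many years the answer was a factor of $\sqrt n$, obtained by sampling. Hajiaghayi, Seddighin, Seddighin, and Sun~\cite{HSSS} broke this barrier with a linear time $O(n^{0.497956})$ approximation. Bringmann, Cohen-Addad, and Das~\cite{BCD} improved the factor to $\tilde O(n^{0.4})$. The current record is due to Nosatzki~\cite{Nos}, who builds on the work of Andoni, Nosatzki, Sinha, and Stein~\cite{ANSS} on longest increasing subsequences. That algorithm estimates the length of the \lcs\ in linear time within a factor of $\exp(\log n/(\log\log n)^c)$, for a constant $c>0$. It is remarked in~\cite{Nos} that no way was found to improve this factor significantly even in time $n^{1.99}$, and we are not aware of a later improvement in truly subquadratic time.

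Edit distance has fared much better. Andoni, Krauthgamer, and Onak~\cite{AKO} approximated it within a polylogarithmic factor in time $n^{1+\varepsilon}$ in 2010. Andoni and Nosatzki~\cite{AN} made the factor a constant, and a recent preprint~\cite{OAI} gives an approximation scheme in time $n^{1+o(1)}$. These results do not give a multiplicative guarantee for \lcs, since the solution may cover only a polynomially small fraction of the two strings.

In this work, we bring \lcs\ to a polylogarithmic factor. Our main result (Theorem~\ref{thm:main}) is an algorithm with an integer parameter $1\le r\le(\log n/\log\log n)^{1/3}$ that achieves
\[
\text{approximation factor }(\log n)^{O(r^2)}\quad\text{in time}\quad n^{1+O(1/r)}.
\]
A constant $r$ gives a polylogarithmic factor in time $O(n^{1+\varepsilon})$ (Corollary~\ref{cor:polylog}). A large $r$, together with subsampling, gives a factor of
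\[
2^{O((\log n)^{2/3}(\log\log n)^{1/3})}
\]
in time $O(n)$ (Theorem~\ref{thm:linear}). The guarantees hold with high probability, and the algorithms output the subsequence itself.

The strongest statement one could hope for is a $(1+\varepsilon)$ approximation in time $n^{1+o(1)}$, as for edit distance. We do not prove this, and we do not obtain a constant factor in truly subquadratic time. Both questions remain open.

\subsection{Related Work}
Rubinstein, Seddighin, Song, and Sun~\cite{RSSS} give a truly subquadratic algorithm whose factor depends on the ratio of the solution size to $n$. Mao and Rubinstein~\cite{MR} give an approximation scheme for \lcs\ in time $n^2/2^{\log^{\Omega(1)}n}$, which is not truly subquadratic. For deterministic algorithms, Boneh, Golan, and Kraus~\cite{BGK} obtain a factor of $O(n^{3/4}\log n)$ in near-linear time. A deterministic version of our polylogarithmic result would imply new circuit lower bounds~\cite{CGLRR}.

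Our proofs are self-contained, but several ingredients have precedents. Sampling a few children at every level of a tree goes back to~\cite{AKO}. Like Nosatzki~\cite{Nos}, we rely on the fact that a short \lcs\ forces the number of matching pairs to be small. Using earlier estimates to guide later ones appears in the work of Saks and Seshadhri~\cite{SS}. The closest recursion to ours is that of~\cite{OAI}. There, an online learner predicts an alignment from the values of earlier rounds, only a few children are evaluated in the current round, and the work is bounded by counting these two kinds of calls. That analysis, like the one in~\cite{MR}, needs the alignment to be close to a predictable shape at most scales. Ours charges instead for the number of bits that describe the alignment, which is what allows a sparse solution. Our update rule adapts Cover's rule for log-optimal portfolios~\cite{Cover}, followed by an information projection in the spirit of Csisz\'ar and Tusn\'ady~\cite{CT}. We compute the projection with the local search used for proportional approval voting by Aziz \textit{et al.}~\cite{Aziz}.

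\section{Preliminaries}
\begin{problem}
Given strings $s$ and $\bar s$ of length $n$, find a longest string $\flcs$ that is a subsequence of both. An $\alpha$-approximation is a common subsequence of length at least $|\flcs|/\alpha$.
\end{problem}

We work on a word RAM with $\Theta(\log n)$-bit words and access to random words. Symbols are integers of magnitude $n^{O(1)}$. We write $\log$ for the binary logarithm and assume that $n$ exceeds a sufficiently large constant. The term w.h.p.\ means with probability $1-n^{-c}$ for any prescribed constant $c$. For a nonnegative vector $y$, $\|y\|$ is the sum of its entries.

A \emph{match} is a pair $(i,j)$ with $s_i=\bar s_j$, and $i$ is its \emph{column}. A \emph{chain} is a set of matches that is strictly increasing in both coordinates. Common subsequences correspond to chains.

An \emph{interval} is a nonempty set $(a,a']=\{a+1,\dots,a'\}$, with \emph{endpoints} $a$ and $a'$. Its \emph{grain} $g(I)$ is the largest power of two that divides both endpoints. Note that $g(I)\le|I|$. A \emph{rectangle} is a product $I\times J$ of two intervals, called its \emph{sides}, and the elements of $I$ are its columns. We identify a match with a $1\times1$ rectangle. We write $I\times J\prec I'\times J'$ if $\max I<\min I'$ and $\max J<\min J'$.

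\section{Organization of the Paper}
Section~\ref{sec:overview} describes the ideas informally. Section~\ref{sec:main} fixes the parameters and derives our results from two lemmas. The first says that every instance has a long chain with a short hierarchical description, and is proved in Section~\ref{sec:structure}. The second says that such a description can be exploited. Its proof uses three algorithms, which we analyze in Sections~\ref{sec:project}, \ref{sec:estimate}, and~\ref{sec:report}.

\section{An Overview of the Algorithm}\label{sec:overview}
This section is only meant to give intuition, and no proof depends on it.

Picture a solution of size $\ell=B^H$ as a tree of rectangles of depth $H$. Each rectangle is \emph{split} into $B$ smaller ones in increasing order, and the leaves are matches. Unless a single symbol already gives a solution of size $\ell$, there are $O(n\ell)$ matches. We can therefore afford to look at a little more than a $1/\ell$ fraction of the columns. This suggests sampling only $q\ll B$ of the $B$ smaller rectangles at every level.

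The difficulty is that we do not know the split. If we choose it after seeing the sample, it may look good only on the sample. If we choose it beforehand, we have nothing to base the choice on.

\subsection{Learning from Earlier Rounds}
We estimate every rectangle in $T$ \emph{rounds}. In round $t$, a rectangle looks at the estimates of \emph{all} the smaller rectangles from rounds $1,\dots,t-1$ and commits to a distribution over splits. It then evaluates this distribution on a fresh \emph{sample} of round-$t$ estimates. Since the commitment precedes the sample, there is no overfitting. A recursive call that skips the sampling must lower the round number, and this happens at most $T$ times on any path of the recursion. Hence the rounds cost only an extra factor of about $B^T$.

To see why a few rounds suffice, ignore the sampling and suppose there are only $m$ splits. Let $V_t(S)$ be the average round-$t$ value of the rectangles in split $S$. In round $t$, choose $S$ with probability proportional to $\prod_{u<t}V_u(S)$, and let $V_t$ be the resulting expected value. The product of these values telescopes:
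\[
\prod_{t=1}^T V_t=\frac1m\sum_S\prod_{t=1}^T V_t(S).
\]
So the geometric mean over the rounds loses only a factor of $m^{1/T}$ against the best split. Also, a geometric mean of averages is at least the average of the geometric means. The bound therefore passes from one level to the next, and the total loss is $m^{H/T}$.

The actual number of splits is exponential in $B$, which makes this bound useless. We instead keep one weight per rectangle, and after each update we turn the weights back into a distribution over splits (Algorithm~\ref{alg:project}). We then pay for describing one rectangle of the split rather than the whole split. We show that, after discarding part of the solution, all the rectangles above a typical leaf can be described with $O(\log n)$ bits in total. The loss becomes $n^{O(1/T)}$. For a polylogarithmic $B$ we can afford $T=\Omega(\log n/\log\log n)$ rounds, and so the loss is polylogarithmic.

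\section{A Polylogarithmic Approximation Algorithm for \lcs}\label{sec:main}
\begin{theorem}\label{thm:main}
For every integer $r$ with $1\le r\le(\log n/\log\log n)^{1/3}$, there is a randomized algorithm that runs in time $n^{1+O(1/r)}$ and outputs a common subsequence of $s$ and $\bar s$. W.h.p.\ the output is a $(\log n)^{O(r^2)}$-approximation of $\flcs$. The hidden constants do not depend on $r$.
\end{theorem}

Taking $r$ to be a large enough multiple of $1/\varepsilon$ gives the following.

\begin{corollary}\label{cor:polylog}
For every fixed $0<\varepsilon\le1$, a $(\log n)^{O(1/\varepsilon^2)}$-approximation of $\flcs$ can be found w.h.p.\ in time $O(n^{1+\varepsilon})$.
\end{corollary}

\begin{theorem}\label{thm:linear}
A $2^{O((\log n)^{2/3}(\log\log n)^{1/3})}$-approximation of $\flcs$ can be found w.h.p.\ in time $O(n)$.
\end{theorem}

\subsection{Parameters and Witness Trees}
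Fix $r$ as in Theorem~\ref{thm:main} and set
\[
\tau=\lceil(\log n)/r\rceil,\qquad M=2^\tau,\qquad N=M^r,\qquad\lambda=\log N=r\tau .
\]
We pad $s$ and $\bar s$ to length $N$ with two different new symbols. From now on, all intervals lie in $(0,N]$. Let $q$ be the least power of two that is at least $\lambda^4$, and set
\[
B=q^r,\qquad T=\lceil\tau/\log B\rceil,\qquad H_{\max}=\lfloor\tau/\log q\rfloor+2r .
\]
We have $\log n\le\lambda\le2\log n$ and $H_{\max}\le3\lambda$. The upper bound on $r$ gives $r^2\log q=O(\tau)$, that is, $B^r=M^{O(1)}$. Moreover, $B^T\le MB$ and $q^{H_{\max}}\le MB^2$. We record that
\begin{equation}\label{eq:params}
B^r,\ B^T,\ q^{H_{\max}}\le M^{O(1)},\qquad \lambda/T\le r\log B,\qquad B^r=(\log n)^{O(r^2)}=n^{o(1)} .
\end{equation}
Since $NM^{O(1)}=n^{1+O(1/r)}$, we can afford any overhead of $M^{O(1)}$.

\begin{definition}
An interval $I$ is \emph{nice} if $|I|\le Mg(I)$. An interval $I'$ is a \emph{part} of $I$ if $I'\subseteq I$ and $|I|\le Mg(I')$. Its \emph{weight} is
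\[
w(I'\mid I)=\frac12\left(\frac{g(I')}{|I|}\right)^3 .
\]
A rectangle is nice if both of its sides are. A rectangle $\pi$ is a part of a rectangle $\rho$ if each side of $\pi$ is a part of the corresponding side of $\rho$. In this case, $w(\pi\mid\rho)$ is the product of the two weights.
\end{definition}

\begin{observation}\label{obs:count}
Every part is nice. A nice rectangle has at most $M^4$ parts, and their weights add up to at most $1$. Every match lies in at most $(\lambda+1)^2M^4$ nice rectangles.
\end{observation}
\begin{proof}
The first claim follows from $|I'|\le|I|$. For a power of two $g\le|I|$, at most $(|I|/g)^2$ subintervals of $I$ have both endpoints divisible by $g$. Taking the least power of two $g\ge|I|/M$ shows that $I$ has at most $M^2$ parts. Summing over all $g$ bounds their total weight by $\frac12\sum_g g/|I|\le1$. Finally, a nice interval of grain $g$ that contains a given position has at most $M$ choices for each endpoint, and there are $\lambda+1$ grains.
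\end{proof}

\begin{definition}
A \emph{pattern} is a sequence $(B_1,\dots,B_H)\in\{1,B\}^H$ with $1\le H\le H_{\max}$ and $\ell_H\le N$, where $\ell_h=B_1\cdots B_h$ and $\ell_0=1$. A \emph{level-$h$ split} of a nice rectangle $\rho$ is a set of at most $B_h$ parts of $\rho$ that is totally ordered by $\prec$.

A \emph{witness tree} for the pattern is a tree of rectangles whose root, at level $H$, is $(0,N]^2$. Every node at level $h\ge1$ has exactly $B_h$ children, which form a level-$h$ split of it. Every node at level $0$ is a match. The \emph{cost} of an edge from $\rho$ to $\pi$ is $\ln(1/w(\pi\mid\rho))$. The cost of the tree is the average, over its leaves, of the total cost of the path from the root to the leaf.
\end{definition}

\subsection{Proofs of the Main Results}
We use the following two lemmas, which are proved in Sections~\ref{sec:structure} and~\ref{sec:report}.

\begin{lemma}\label{lem:witness}
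If $|\flcs|\ge1$, then some pattern with $\ell_H\ge|\flcs|/B^{O(r)}$ has a witness tree of cost $O(\lambda)$.
\end{lemma}

\begin{lemma}\label{lem:report}
Given a pattern and a round $t\in\{1,\dots,T\}$, Algorithm~\ref{alg:report} runs in expected time $NM^{O(1)}$ and outputs a chain of size at most $\ell_H$. If the pattern has a witness tree of cost $\Gamma$, then for some $t$ the expected size of the output is at least $\ell_H\,(e^{-\Gamma/T-18}-1/N)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $|\flcs|\ge1$. Consider the pattern of Lemma~\ref{lem:witness}. By~\eqref{eq:params}, we have $e^{-\Gamma/T-18}\ge B^{-O(r)}=n^{-o(1)}$. Thus, for a fixed $\theta=B^{-O(r)}$ and some $t$, the expected output size of Algorithm~\ref{alg:report} is at least $\theta\ell_H$. The size never exceeds $\ell_H$, so it is at least $\theta\ell_H/2$ with probability at least $\theta/2$. We abort any execution that takes more than $4/\theta$ times the bound on the expected running time. By Markov's inequality, the success probability is still at least $\theta/4$.

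For every pattern and every $t$, we perform $O(\lambda/\theta)$ independent executions, and we output the longest chain found. W.h.p.\ its size is at least
\[
\theta\ell_H/2\ge|\flcs|/B^{O(r)}=|\flcs|/(\log n)^{O(r^2)} .
\]
There are at most $2^{H_{\max}+1}=M^{O(1)}$ patterns, and $1/\theta=M^{O(1)}$. Hence the total time is $NM^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Let $r=\lfloor\frac12(\log n/\log\log n)^{1/3}\rfloor$. This value is allowed in Theorem~\ref{thm:main} for every length $n'$ between $\sqrt n$ and $n$. Choose a power of two $D\ge2$ with $D=n^{O(1/r)}$ such that the algorithm takes time at most $n'D$ on all these lengths.

Keep every character of $s$ and of $\bar s$ independently with probability $1/D$. W.h.p.\ both sampled strings have length at most $n'=\lceil2n/D\rceil$. If so, we pad them to length $n'$ and apply Theorem~\ref{thm:main}, which takes time $O(n)$. We also find a single match of $s$ and $\bar s$, if there is one, by radix sort. We output the better of the two solutions.

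The matches of a fixed longest chain survive independently, each with probability $1/D^2$. If $|\flcs|\ge cD^2\log n$ for a large constant $c$, then by the Chernoff bound at least $|\flcs|/(2D^2)$ of them survive w.h.p. Otherwise, a single match is a $(cD^2\log n)$-approximation. In both cases the factor is at most $D^2(\log n)^{O(r^2)}$. Both $(\log n)/r$ and $r^2\log\log n$ are $O((\log n)^{2/3}(\log\log n)^{1/3})$, and the theorem follows.
\end{proof}

\section{Decomposition into Rectangles}\label{sec:structure}
In this section we prove Lemma~\ref{lem:witness}. The construction is only used in the analysis. We first organize a long chain into a tree of depth $2r-1$ with large degrees. We then replace each node of this tree by a $B$-ary tree of small cost.

For $1\le i,j\le r$, a \emph{frame of type $(i,j)$} is a rectangle $I\times J$ with
\[
g(I)\ge M^{i-1},\quad|I|\le M^i,\quad g(J)\ge M^{j-1},\quad|J|\le M^j .
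\]
The root $(0,N]^2$ is a frame of type $(r,r)$. A frame is partitioned into \emph{cells} of size $M^{i-1}\times M^{j-1}$, which are arranged in at most $M$ vertical and at most $M$ horizontal \emph{strips}. A \emph{grid rectangle} of the frame is a rectangle that is a union of its cells. Note that a grid rectangle is a part of every grid rectangle that contains it.

\begin{lemma}\label{lem:frames}
Let $C$ be a nonempty chain in a frame of type $(i,j)$. There are grid rectangles $F_1\prec F_2\prec\cdots$, each containing a match of $C$, that together contain at least half of $C$. If $(i,j)=(1,1)$, each $F_l$ is a match. Otherwise, each $F_l$ is a frame of type $(i-1,j)$ or $(i,j-1)$.
\end{lemma}
\begin{proof}
If $(i,j)=(1,1)$, we take the matches of $C$. Otherwise, we partition $C$ into groups as follows. Let $p$ be the first remaining match. The next group consists of all remaining matches that share a vertical or a horizontal strip with $p$. The matches of each of these two kinds form a prefix of the remaining chain. So the group is the longer of the two prefixes, and it lies in a single strip.

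The cells of all earlier groups are at most the cell of $p$ in both coordinates. The cells of all later groups are strictly greater than it in both coordinates. Hence the smallest grid rectangles containing the odd-numbered groups are ordered by $\prec$, and the same holds for the even-numbered groups. We keep the family that has more matches.

If a group lies in a vertical strip and $i\ge2$, its rectangle is a frame of type $(i-1,j)$. If it lies in a vertical strip and $i=1$, it is a single match. It then also lies in a horizontal strip, and $j\ge2$, so its rectangle is a frame of type $(i,j-1)$. Horizontal strips are symmetric.
\end{proof}

Let $A=B+2$. The next lemma discards a small margin around every node. The margins let us round the endpoints, which makes them cheap to describe.

\begin{lemma}\label{lem:trim}
Let $k\ge1$, and let $F_1\prec\cdots\prec F_{2A^k}$ be grid rectangles of a frame $F$. There is a complete $B$-ary tree of grid rectangles of depth $k$ with the following properties. Its root is $F$, and its leaves are among the $F_l$. The children of each node are parts of it and are ordered by $\prec$. The average cost of a root-to-leaf path is $O(\log M)$. Moreover, $B^k\ge\frac14\cdot2A^k$.
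\end{lemma}
\begin{proof}
The $F_l$ occupy different vertical strips, so $2A^k\le M$ and $k\le\log M\le\lambda$. Thus $(B/A)^k\ge1-2k/B\ge1/2$, which proves the last claim.

A \emph{window} of height $h$ is a set of indices $(z,z+A^h]$. Choose $\sigma\in\{0,\dots,A^k-1\}$ uniformly at random, and let the root be the window $(\sigma,\sigma+A^k]$. A window of height $h\ge1$ consists of $A$ consecutive windows of height $h-1$. We discard the first and the last, and the other $B$ are its children.

We now assign a rectangle to every node. We describe the first side; the second is treated in the same way, with the same $\sigma$. Let $G$ be the width of a cell of $F$. Let $u_0$ be the left endpoint of the first side of $F$, and let $u_l$ be the right endpoint of the first side of $F_l$. The $u_l$ are strictly increasing multiples of $G$, and $u_{2A^k}-u_0\le MG$. The \emph{span} of a window $(z,z+A^h]$ is $(u_z,u_{z+A^h}]$.

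The root is assigned $F$, and a leaf $\{l\}$ is assigned $F_l$. For a node $(z,z+A^h]$ with $1\le h<k$, consider its two \emph{margins}
\[
[u_z,\ u_{z+A^{h-1}}]\qquad\text{and}\qquad[u_{z+A^h-A^{h-1}},\ u_{z+A^h}] .
\]
Let $g$ be the largest power of two that does not exceed the length of either margin. Then $g\ge G$. We choose a multiple of $g$ from each margin, and use these as the endpoints of the side.

The side of every non-root node lies in its span, and the side of every internal node contains the spans of its children. So all nodes are grid rectangles, and the children of a node are $\prec$-ordered parts of it.

It remains to bound the cost. Consider a node of height $h$ with side $I$, whose parent has side $I^+$. This side contributes $\ln2+3\ln(|I^+|/g(I))$ to the cost of the edge. We always have $|I^+|/g(I)\le M$, and we use this bound for $h\in\{0,1,k-1\}$. For the other heights, define for $0\le p\le2A^k$
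\[
\Lambda_h(p)=\ln\big(u_{\min(p+A^h,\,2A^k)}-u_{\max(p-A^h,\,0)}\big),\qquad\Delta_h(p)=\Lambda_{h+1}(p)-\Lambda_{h-2}(p).
\]
The function $\Lambda_h(p)$ is nondecreasing in $h$ and lies between $\ln G$ and $\ln(MG)$. Therefore
\begin{equation}\label{eq:telescope}
\Delta_h(p)\ge0\qquad\text{and}\qquad\sum_{h\ge2}\Delta_h(p)\le3\ln M .
\end{equation}
Let the node be $(z,z+A^h]$ with $2\le h\le k-2$. Put $p=z+A^{h-2}$ and $p'=z+A^h-A^{h-2}$. The two margins have lengths at least $e^{\Lambda_{h-2}(p)}$ and $e^{\Lambda_{h-2}(p')}$, respectively. The span of the parent has length at most $e^{\Lambda_{h+1}(p)}$, and also at most $e^{\Lambda_{h+1}(p')}$. Since $g(I)$ is more than half the length of the shorter margin,
\[
\ln(|I^+|/g(I))\le\ln2+\Delta_h(p)+\Delta_h(p') .
\]

Now follow a uniformly random root-to-leaf path. At each height, $p$ equals $\sigma$ plus an offset that is independent of $\sigma$. So $p$ takes any given value with probability at most $A^{-k}$, and the same holds for $p'$. By~\eqref{eq:telescope}, the expected sum of $\Delta_h(p)+\Delta_h(p')$ over all heights is at most
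\[
2\cdot A^{-k}(2A^k+1)\cdot3\ln M\le18\ln M .
\]
Adding up both sides, the expected cost of the path is $O(k+\log M)=O(\log M)$. Some value of $\sigma$ achieves this bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:witness}]
Apply Lemma~\ref{lem:frames} recursively, starting from the root and a longest chain. This gives a tree whose internal nodes are frames and whose leaves are matches at depth exactly $2r-1$. It has at least $|\flcs|/2^{2r-1}$ leaves.

Next, we make the degrees uniform. Call $1,2A,2A^2,\dots$ the \emph{standard} degrees. At most $\lambda+1$ of them are at most $N$. We process the depths from the bottom up. At each depth, we first remove the nodes that have lost all their children. We then delete children until every node at this depth has the largest standard degree that does not exceed its current degree. Finally, we keep only the nodes with one standard degree, chosen to retain the most leaves. All subtrees one level below have the same size, so each depth loses a factor of at most $2A(\lambda+1)$ in the number of leaves. At the end, all nodes of the same depth have the same degree.

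If the degree at some depth is $1$, we keep its edges as a level with $B_h=1$. Each such edge costs $O(\log M)$. If the degree is $2A^k$, we replace each node and its children by the tree of Lemma~\ref{lem:trim}. This yields $k$ levels with $B_h=B$ and loses a factor of at most $4$.

The leaves form a chain, so $\ell_H\le N$. Hence at most $\lambda/\log B=\tau/\log q$ levels have $B_h=B$, and fewer than $2r$ levels have $B_h=1$. We have thus built a witness tree for a valid pattern. Its cost is $(2r-1)\cdot O(\log M)=O(\lambda)$, and
\[
\ell_H\ge|\flcs|/(16A(\lambda+1))^{2r-1}=|\flcs|/B^{O(r)}.\qedhere
\]
\end{proof}

\section{Algorithm \ref{alg:project}: From Weights to Splits}\label{sec:project}
For the rest of the paper we fix a pattern. Let $W$ be the least power of two that is at least $(\lambda+1)M^4$. A \emph{lottery} for a nice rectangle $\rho$ at level $h$ is a multiset of $W$ level-$h$ splits of $\rho$. Its \emph{marginal} $x(\pi)$ is the fraction of these splits that contain $\pi$. We use the same letter for a lottery and for its vector of marginals. Note that $x(\pi)\le1$ and $\|x\|\le B_h$.

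\begin{tcolorbox}
\textsf{Inputs:} a nice rectangle $\rho$, a level $h$, and a positive vector $y$ on the parts of $\rho$.\\
\textsf{Output:} a lottery $x$ with positive marginals.\\
\textsf{Guarantee:} every level-$h$ split $S$ of $\rho$ satisfies
\begin{equation}\label{eq:fair}
\sum_{\pi\in S}\frac{y(\pi)}{x(\pi)}\le\Big(1+\frac1\lambda\Big)^2\|y\| .
\end{equation}
\end{tcolorbox}

In Algorithm~\ref{alg:project}, $m$ is the number of parts of $\rho$, and $\nu(\pi)$ is the current number of splits in $\mathcal F$ that contain $\pi$. All ties are broken by a fixed rule.

\begin{algorithm}[ht]
\KwData{$\rho$, $h$, and $y$.}
\KwResult{A lottery.}
$\mathcal F\leftarrow$ a multiset of $W-m$ empty splits\;
\While{some split $S$ has $\sum_{\pi\in S}y(\pi)/(\nu(\pi)+1)>(1+1/\lambda)\|y\|/(W-m)$}{
remove from $\mathcal F$ a split $S'$ that minimizes $\sum_{\pi\in S'}y(\pi)/\nu(\pi)$\;
insert $S$ into $\mathcal F$\;
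}
\Return $\mathcal F$ together with the $m$ splits of size one\;
\caption{$\Project(y)$}\label{alg:project}
\end{algorithm}

\begin{lemma}\label{lem:project}
The output of Algorithm~\ref{alg:project} satisfies~\eqref{eq:fair}. If the entries of $y$ are rationals with $M^{O(1)}$ bits, the running time is $M^{O(1)}$.
\end{lemma}
\begin{proof}
The output has $x(\pi)=(\nu(\pi)+1)/W$. Since $W\ge(\lambda+1)m$, we have $W/(W-m)\le1+1/\lambda$. So the stopping condition implies~\eqref{eq:fair}.

For the running time, consider the potential $\sum_\pi y(\pi)\sum_{i=1}^{\nu(\pi)}1/i$. It lies between $0$ and $\|y\|(1+\ln W)$. Removing a split $S'$ lowers it by $\sum_{\pi\in S'}y(\pi)/\nu(\pi)$. These amounts add up to at most $\|y\|$ over all $S'\in\mathcal F$, so the smallest is at most $\|y\|/(W-m)$. The removal does not increase any $\nu(\pi)$. Hence inserting $S$ raises the potential by more than $(1+1/\lambda)\|y\|/(W-m)$. It follows that there are at most $\lambda W(1+\ln W)$ iterations.

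Testing the loop condition amounts to finding a heaviest path with at most $B_h$ vertices in the acyclic graph that $\prec$ defines on the parts. A dynamic program does this in time $M^{O(1)}$ with exact arithmetic.
\end{proof}

\section{Algorithm \ref{alg:estimate}: Estimation in Rounds}\label{sec:estimate}
We first define a family of random tables and bound their values, with no regard for the running time. Section~\ref{sec:fast} then shows how to generate them quickly.

\subsection{The Random Tables}
The \emph{key} of an interval is its unique element that is divisible by the highest power of two. The key of a rectangle is the key of its first side. The rectangles of a split have disjoint columns, and so they have distinct keys.

Let $K_h=B/q$ if $B_h=B$, and $K_h=1$ if $B_h=1$. Put $q_h=B_h/K_h$. A \emph{coloring} $\chi$ at level $h$ gives each column an independent, uniformly random color from $\{1,\dots,K_h\}$. The color $\chi(\pi)$ of a rectangle is the color of its key.

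A \emph{table} assigns a nonnegative number to every nice rectangle. Let $\eta=1/N$. Given a nice rectangle $\rho$, a level $h$, tables $Y_1,Y_2,\dots$, and colorings $\chi_1,\chi_2,\dots$, we define lotteries $x_1,x_2,\dots$ for $\rho$ as follows. We start with $x_1=\Project(w(\cdot\mid\rho))$. For $u\ge1$, with $\pi$ ranging over the parts of $\rho$, we set
\begin{align}
Z_u(k)&=\frac1{q_h}\sum_{\pi:\,\chi_u(\pi)=k}x_u(\pi)\,Y_u(\pi)\qquad\text{for each color }k,\label{eq:Z}\\
y_u(\pi)&=x_u(\pi)\,\frac{\eta+Y_u(\pi)}{\eta+Z_u(\chi_u(\pi))},\label{eq:y}\\
x_{u+1}&=\Project(y_u).\label{eq:x}
\end{align}
Note that $x_u$ depends only on the tables and colorings with index less than $u$.

\begin{definition}\label{def:tables}
For $0\le h\le H$ and $1\le t\le T$, the random table $X_{h,t}$ is generated as follows. If $h=0$, then $X_{0,t}(\rho)$ is $1$ when $\rho$ is a match and $0$ otherwise. If $h\ge1$, draw independently
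\begin{itemize}
\item a table $Y_u$ distributed as $X_{h-1,u}$, for each $u=1,\dots,t$,
\item colorings $\chi_1,\dots,\chi_t$, and a uniformly random color $k^*$.
\end{itemize}
For every nice rectangle $\rho$, let $X_{h,t}(\rho)$ be the value $Z_t(k^*)$ given by~\eqref{eq:Z}--\eqref{eq:x}.
\end{definition}

Equation~\eqref{eq:Z} gives $Z_u(k)\le K_h\max_\pi Y_u(\pi)$. By induction, all entries at level $h$ are at most $K_1\cdots K_h\le N$. In particular,
\begin{equation}\label{eq:range}
|\ln(\eta+Z_u(k))|\le\lambda .
\end{equation}

We measure the progress of the rounds by
\[
\Psi_h(\rho)=\frac1T\sum_{t=1}^T\E\ln(\eta+X_{h,t}(\rho)) .
\]
The next lemma is the heart of the analysis.

\begin{lemma}\label{lem:level}
Let $\rho$ be nice, and let $S$ be a level-$h$ split of $\rho$ with exactly $B_h$ rectangles. Then
\[
\Psi_h(\rho)\ge\frac1{B_h}\sum_{\pi\in S}\left(\Psi_{h-1}(\pi)-\frac1T\ln\frac1{w(\pi\mid\rho)}\right)-\frac6\lambda .
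\]
\end{lemma}
\begin{proof}
Draw independent tables $Y_1,\dots,Y_T$ and colorings $\chi_1,\dots,\chi_T$ as in Definition~\ref{def:tables}, and run~\eqref{eq:Z}--\eqref{eq:x} for $T$ rounds. The first $t$ rounds are distributed as in the definition of $X_{h,t}$. Therefore
\begin{equation}\label{eq:law}
\E\ln(\eta+X_{h,t}(\rho))=\E\,\frac1{K_h}\sum_k\ln(\eta+Z_t(k)) .
\end{equation}
For a positive vector $v$ on the parts of $\rho$, let $\Phi(v)=\frac1{B_h}\sum_{\pi\in S}\ln v(\pi)$. If $x=\Project(y)$, then the concavity of $\ln$ and~\eqref{eq:fair} give
\begin{equation}\label{eq:proj}
\Phi(y)-\Phi(x)\le\ln\left(\frac1{B_h}\sum_{\pi\in S}\frac{y(\pi)}{x(\pi)}\right)\le\ln\frac{\|y\|}{B_h}+\frac2\lambda .
\end{equation}

\emph{The projection loses little.} Let $m_k$ be the sum of $x_t(\pi)$ over the parts $\pi$ with $\chi_t(\pi)=k$. By~\eqref{eq:Z} and~\eqref{eq:y},
\[
\|y_t\|=\sum_k\frac{\eta\,m_k+q_hZ_t(k)}{\eta+Z_t(k)}\le\sum_k\max\{m_k,q_h\} .
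\]
If $B_h=1$, this is at most $1$. Suppose $B_h=B$, and condition on $x_t$, which is independent of $\chi_t$. A split contains at most one rectangle with any given key. So the total marginal of the parts with a given key is at most $1$, and these totals add up to at most $B$. Hence $m_k$ is a sum of independent variables in $[0,1]$, and both its mean and its variance are at most $B/K_h=q$. This gives $\E\max\{m_k,q\}\le q+\sqrt q$. In both cases, $\E\|y_t\|\le B_h(1+q^{-1/2})$. By~\eqref{eq:proj} and Jensen's inequality,
\begin{equation}\label{eq:step1}
\E\,\Phi(x_{t+1})\ge\E\,\Phi(y_t)-q^{-1/2}-2/\lambda\ge\E\,\Phi(y_t)-3/\lambda .
\end{equation}

\emph{The update gains what the round loses.} Let $n_k$ be the number of rectangles of $S$ that have color $k$ under $\chi_t$. By~\eqref{eq:y},
\[
\Phi(y_t)=\Phi(x_t)+\frac1{B_h}\sum_{\pi\in S}\ln(\eta+Y_t(\pi))-\sum_k\frac{n_k}{B_h}\ln(\eta+Z_t(k)) .
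\]
We would like to replace $n_k/B_h$ by $1/K_h$. If $B_h=1$, the two are equal. Otherwise, the keys in $S$ are distinct, so $n_k$ is binomial with mean $q$ and $\E|n_k-q|\le\sqrt q$. By~\eqref{eq:range}, the replacement changes the expectation by at most
\[
\lambda\cdot K_h\sqrt q/B=\lambda/\sqrt q\le1/\lambda .
\]
Together with~\eqref{eq:law} and~\eqref{eq:step1}, we obtain
\[
\E\,\Phi(x_{t+1})-\E\,\Phi(x_t)\ge\frac1{B_h}\sum_{\pi\in S}\E\ln(\eta+X_{h-1,t}(\pi))-\E\ln(\eta+X_{h,t}(\rho))-\frac4\lambda .
\]

Sum this inequality over $t=1,\dots,T$. Marginals are at most $1$, so $\Phi(x_{T+1})\le0$. The weights add up to at most $1$, so~\eqref{eq:proj} gives $\Phi(x_1)\ge\Phi(w(\cdot\mid\rho))-2/\lambda$. Dividing by $T$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:value}
If the pattern has a witness tree of cost $\Gamma$, then for some $t$,
\[
\E X_{H,t}\big((0,N]^2\big)\ge e^{-\Gamma/T-18}-1/N .
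\]
\end{lemma}
\begin{proof}
Every leaf $\rho$ has $\Psi_0(\rho)=\ln(1+\eta)\ge0$. Applying Lemma~\ref{lem:level} at every internal node of the tree gives
\[
\Psi_H\big((0,N]^2\big)\ge-\Gamma/T-6H/\lambda\ge-\Gamma/T-18 .
\]
Some round $t$ does at least as well as the average, and Jensen's inequality gives the claim.
\end{proof}

\subsection{Generating the Tables Quickly}\label{sec:fast}
In Definition~\ref{def:tables}, the last table $Y_t$ is only read at rectangles of color $k^*$. This allows us to discard most columns before generating it.

For a column $i$, call the numbers $2^e\lfloor i/2^e\rfloor$ and $2^e\lceil i/2^e\rceil$, for $0\le e\le\lambda$, the \emph{candidate keys} of $i$. There are at most $2(\lambda+1)$ of them.

\begin{observation}\label{obs:key}
If $i\in I$, then the key of $I$ is a candidate key of $i$.
\end{observation}
\begin{proof}
Let the key be $p$, an odd multiple of $2^e$. Both $p-2^e$ and $p+2^e$ are divisible by $2^{e+1}$, so neither is in $I$. Hence $|i-p|<2^e$.
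\end{proof}

Algorithm~\ref{alg:estimate} operates inside a \emph{working rectangle} $I_0\times J_0$, which stays fixed throughout the recursion. It receives a set of columns $C\subseteq I_0$. Tables are stored in balanced search trees, and missing entries are read as zero. We assume that a sorted list of the occurrences in $\bar s$ has been prepared for every symbol, which takes time $O(N\log N)$ once.

\begin{algorithm2e}[ht]
\KwData{A level $h$, a round $t$, and a set of columns $C\subseteq I_0$.}
\KwResult{A table $X$ and a set of matches $Q$.}
\If{$h=0$}{
$Q\leftarrow$ the set of matches in $C\times J_0$\;
\Return the table that is $1$ on the matches of $Q$, together with $Q$\;
}
draw colorings $\chi_1,\dots,\chi_t$ of $I_0$ and a color $k^*$\;
\For{$u\leftarrow1$ \KwTo $t-1$}{
$Y_u\leftarrow$ the table returned by $\Estimate(h-1,u,C)$\;
}
$C'\leftarrow\{i\in C:\ \chi_t(p)=k^*\text{ for some candidate key }p\in I_0\text{ of }i\}$\;
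$(Y_t,Q)\leftarrow\Estimate(h-1,t,C')$\;
\For{each nice $\rho\subseteq I_0\times J_0$ that contains a match of $Q$}{
$X(\rho)\leftarrow Z_t(k^*)$, computed by~\eqref{eq:Z}--\eqref{eq:x}\;
}
\Return $(X,Q)$\;
\caption{$\Estimate(h,t,C)$}\label{alg:estimate}
\end{algorithm2e}

\begin{lemma}\label{lem:estimate}
Suppose the working rectangle contains $R$ matches. Then $\Estimate(h,t,I_0)$ runs in expected time $M^{O(1)}(|I_0|+R/\ell_h)$. On the nice rectangles inside $I_0\times J_0$, its table has the same joint distribution as $X_{h,t}$.
\end{lemma}
\begin{proof}
\emph{Correctness.} Use the same random choices in the algorithm and in Definition~\ref{def:tables}. We show by induction on $h$ that $\Estimate(h,t,C)$ agrees with $X_{h,t}$ on every nice $\rho\subseteq C\times J_0$. This is clear for $h=0$, so let $h\ge1$.

By induction, $Y_1,\dots,Y_{t-1}$ are correct on all parts of $\rho$, and hence so is the lottery $x_t$. If a part $\pi$ has $\chi_t(\pi)=k^*$, then all its columns lie in $C'$ by Observation~\ref{obs:key}. So $Y_t(\pi)$ is correct too, and these are the only entries of $Y_t$ used in $Z_t(k^*)$. Finally, the table $Y_t$ only stores rectangles that contain a match of $Q$. Thus, if $\rho$ contains no such match, the correct value is zero.

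\emph{The cost of one call.} Entries at level $h$ are multiples of $(qW)^{-h}$ and are at most $N$, so they have $O(\lambda^2)$ bits. By Lemma~\ref{lem:project}, each entry takes time $M^{O(1)}$ to compute. By Observation~\ref{obs:count}, a call computes $M^{O(1)}|Q|$ entries. Apart from its recursive calls, it therefore takes time $M^{O(1)}(|I_0|+|Q|)$.

\emph{The recursion.} The calls at level $0$ correspond to the sequences
\[
t=t_h\ge t_{h-1}\ge\cdots\ge t_0\ge1 .
\]
There are at most $2^{H+T}$ of them, and at most $(H+1)2^{H+T}$ calls in total. Fix such a sequence and a column, and consider the step from level $j$ to level $j-1$.
\begin{itemize}
\item If $t_{j-1}=t_j$, the column is kept with probability at most $2(\lambda+1)/K_j\le q^2/B_j$. These events are independent for different steps.
\item If $t_{j-1}<t_j$, the column is kept with probability $1\le B/B_j$. There are fewer than $T$ such steps.
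\end{itemize}
So the column reaches level $0$ with probability at most $q^{2H}B^T/\ell_h$. Each set $Q$ created at level $0$ is returned by at most $H+1$ calls. Hence the expected sum of $|Q|$ over all calls is at most
\[
(H+1)\,2^{H+T}q^{2H}B^T\cdot R/\ell_h .
\]
By~\eqref{eq:params}, this is $M^{O(1)}R/\ell_h$, and the number of calls is $M^{O(1)}$.
\end{proof}

\section{Algorithm \ref{alg:report}: Reporting the Solution}\label{sec:report}
The last step turns the lotteries into an actual chain. Algorithm~\ref{alg:report} draws a split from the round-$t$ lottery and recurses on its rectangles. Every call uses fresh randomness. The initial call is $\Report((0,N]^2,H,t)$. For a symbol $c$, we write $\fr_c(I)$ for the number of its occurrences in $s$ at the positions of $I$, and $\overline{\fr}_c(J)$ for the corresponding number in $\bar s$.

\begin{algorithm2e}[ht]
\KwData{A nice rectangle $\rho=I\times J$, a level $h$, and a round $t$.}
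\KwResult{A chain in $\rho$.}
\If{$\min\{\fr_c(I),\overline{\fr}_c(J)\}\ge\ell_h$ for some symbol $c$}{
\Return a chain of $\ell_h$ matches of $c$ in $\rho$\;
}
\If{$h=0$}{\Return the empty chain\;}
\For{$u\leftarrow1$ \KwTo $t-1$}{
$Y_u\leftarrow$ the table returned by $\Estimate(h-1,u,I)$ with working rectangle $\rho$\;
draw a coloring $\chi_u$ of $I$\;
}
compute the lottery $x_t$ for $\rho$ at level $h$ by~\eqref{eq:Z}--\eqref{eq:x}\;
$S\leftarrow$ a uniformly random split from the lottery $x_t$\;
\Return $\bigcup_{\pi\in S}\Report(\pi,h-1,t)$\;
\caption{$\Report(\rho,h,t)$}\label{alg:report}
\end{algorithm2e}

\begin{proof}[Proof of Lemma~\ref{lem:report}]
A level-$h$ split is ordered by $\prec$ and has at most $B_h$ rectangles. By induction, a call at level $h$ outputs a chain in $\rho$ of size at most $\ell_h$.

\emph{The size of the output.} Let $v_h(\rho)=\E X_{h,t}(\rho)$. In Definition~\ref{def:tables}, the lottery $x_t$, the table $Y_t$, and the pair $(\chi_t,k^*)$ are independent. Each part has color $k^*$ with probability $1/K_h$. Therefore
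\begin{equation}\label{eq:mean}
v_h(\rho)=\frac1{B_h}\sum_\pi\E[x_t(\pi)]\;v_{h-1}(\pi) .
\end{equation}
Since $\|x_t\|\le B_h$, it follows by induction that $v_h(\rho)\le1$.

We claim that $\Report(\rho,h,t)$ outputs at least $\ell_hv_h(\rho)$ matches in expectation. If it returns $\ell_h$ matches of one symbol, this follows from $v_h(\rho)\le1$. If it returns the empty chain at level $0$, then $\rho$ contains no match and $v_0(\rho)=0$. Otherwise, by Lemma~\ref{lem:estimate}, its lottery has the same distribution as the one in~\eqref{eq:mean}. The recursive calls use fresh randomness, so by induction the expected size is at least
\[
\sum_\pi\E[x_t(\pi)]\;\ell_{h-1}v_{h-1}(\pi)=\ell_hv_h(\rho) .
\]
The bound stated in the lemma now follows from Lemma~\ref{lem:value}.

\emph{The running time.} The first test takes time $O((|I|+|J|)\log N)$ by sorting. If it fails, the number of matches in $\rho$ is
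\[
R=\sum_c\fr_c(I)\,\overline{\fr}_c(J)\le\ell_h\sum_c\big(\fr_c(I)+\overline{\fr}_c(J)\big)=\ell_h(|I|+|J|) .
\]
Thus $R/\ell_{h-1}\le B(|I|+|J|)$. By Lemmas~\ref{lem:project} and~\ref{lem:estimate}, the call takes expected time $M^{O(1)}(|I|+|J|)$, apart from its recursive calls to \Report. This bound holds conditioned on everything that happened before the call. The rectangles visited at any one level are ordered by $\prec$, so their side lengths add up to at most $2N$. Summing over the $H+1$ levels, the total expected time is $NM^{O(1)}$.
\end{proof}

\end{document}
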